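\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}
\title{The exceptional zero formula for symmetric powers of modular forms: arbitrary slope}
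\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the exceptional zero formula of Greenberg and Benois for the symmetric powers of a non-CM newform at an odd prime of good reduction, ordinary or not. The slope is arbitrary. We assume only that the refinement is non-critical and that the ratio of the Satake parameters is not a root of unity. An appendix supplies the slope decomposition needed to move the weight.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $f$ be a newform of weight $k\geq2$ and level $N$, let $p\nmid N$ be an odd prime, and let $\alpha,\beta$ be the roots of the Hecke polynomial of $f$ at $p$. For $n=2m$ put
\[\rho_n=(\Sym^n\rho_f)\otimes(\det\rho_f)^{-m}.\]
When $m$ is odd, $L(1,\rho_n)$ is a non-zero critical value. The $p$-adic $L$-function $L_p(s,\rho_n,\alpha)$ nevertheless vanishes at $s=1$, because Frobenius has the eigenvalue $1$ and the interpolation factor contains $1-p^{s-1}$. Greenberg \cite{Gr} in the ordinary case, and Benois \cite{Ben} in general, defined an invariant $\mc L(\rho_n,\alpha)$ by Galois cohomology and predicted the following.

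\begin{conjecture}\label{conj}
Let $\mc E^+$ be the rest of the interpolation factor at $s=1$, and let $\Omega$ be the period.
\begin{enumerate}
\item[(i)] The zero of $L_p(s,\rho_n,\alpha)$ at $s=1$ is simple.
\item[(ii)] $L_p'(1,\rho_n,\alpha)=\mc L(\rho_n,\alpha)\,\mc E^+L(1,\rho_n)/\Omega$.
\end{enumerate}
\end{conjecture}

Harron \cite{Har} proved this when $f$ has complex multiplication and $\alpha$ is a unit. In Theorem \ref{main} we prove (ii) for non-CM $f$, every odd $m$ and any slope $\ord_p\alpha$, under the hypothesis
\begin{equation}\tag{H}\label{H}
\alpha/\beta\text{ is not a root of unity, and }\rho_f|_{G_{\QQ_p}}\text{ is non-split if }\ord_p\alpha=k-1.
\end{equation}
Part (i) is then equivalent to $\mc L(\rho_n,\alpha)\neq0$. We do not prove this non-vanishing, which is open even for $n=2$. Nor do we treat the case where $\alpha/\beta$ is a root of unity (for instance $a_p=0$), in which further trivial zeroes can appear.

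In the CM case, $\rho_n$ decomposes into pieces of dimension at most two. This is the basis of \cite{Har} and of its non-ordinary sequel by Harron and Lei \cite{HL}. For $n=2$ and ordinary $f$, formula (ii) is due to Dasgupta \cite{Das}, following Citro and Hida. It comes from a factorization of the Rankin--Selberg $p$-adic $L$-function, which Arlandini and Loeffler \cite{AL} extended to non-ordinary forms. Our main interest is thus in $n\geq6$ and non-ordinary $f$. The formulas of Rosso \cite{Ros}, Liu--Rosso \cite{LR} and Barrera Salazar--Graham--Williams \cite{BGW} concern trivial zeroes caused by monodromy at $p$, whereas $\rho_n$ is crystalline. On the arithmetic side, Harron and Jorza \cite{HJ} expressed symmetric power $L$-invariants through derivatives of Hecke eigenvalues.

We obtain $L_p$ from an Eisenstein series on $\Sp_{4m}$, following B\"ocherer--Schmidt \cite{BS} and Liu \cite{Liu1,Liu2}, with Panchishkin's projection method \cite{Pan}. Each Fourier coefficient has the trivial zero of a quadratic character, and its derivative is the logarithm of a $p$-unit. The Siegel--Weil formula turns these logarithms into sums along periodic chains of lattices in a definite quadratic space of dimension $2m+2$. We show that the same sums compute the derivative of a Hecke operator in a family on $\SO_{2m+2}$ through $\rho_n\oplus1$. Differentiating in the weight goes back to Greenberg--Stevens \cite{GS}, and we identify the derivative with $\mc L$ by Ribet's method, as in \cite{BC,DDP}. The quadratic space we need does not always exist over $\QQ$, so this step takes place over a real quadratic field. It requires small slope, and a second deformation removes that restriction.

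\subsection{Notation and conventions}
Throughout, $m$ is odd. We fix an isomorphism $\CC\cong\CC_p$, and $E$ is a sufficiently large finite extension of $\QQ_p$. We take $\ord_pp=1$ and $\log_pp=0$. The cyclotomic character $\chi_p$ is also viewed as the identity character of $\ZZ_p^\times$, and $\langle\cdot\rangle$ is the projection to $1+p\ZZ_p$.

The field $F$ is either $\QQ$ or a fixed real quadratic field in which $p$ is inert. Put $d=[F:\QQ]$ and $q=p^d$. Write $\Nm$ for the norm and $O_p$ for the integers of $F_p$. We fix a non-empty finite set $\Sigma\not\ni p$ of primes containing those dividing $N\operatorname{disc}F$. Global Galois representations and cohomology classes are unramified outside $\Sigma\cup\{p\}$.

We write $D(V)$ for the $(\varphi,\Gamma)$-module of $V$ over the Robba ring $\mc R$ of $F_p$, and $\mc R(\delta)$ for the rank one module of a character $\delta$ of $F_p^\times$; see \cite{KPX}. Submodules are saturated, Frobenius means $\varphi^d$, and $\chi_p$ has weight $+1$. Thus $\Nm^h\gamma^{\ord_p}$ is crystalline, with weight $h$ and Frobenius eigenvalue $\gamma$. We have $H^1(\mc R)=\Hom(F_p^\times,E)$. An extension of de Rham modules is de Rham if the weights of the submodule exceed those of the quotient.

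A distribution of order $\nu$ on $\ZZ_p^\times$ is determined by its values on locally polynomial functions in more than $\nu$ consecutive degrees. It exists if those values satisfy the growth condition (Amice--V\'elu, Vi\v sik).

\subsection{Automorphic input}\label{input}
We use the following facts for $\Sp_{2m}$ over $F$, and for a group $\SO_{2m+2}$ that is compact at infinity and split at all finite places.

Discrete automorphic representations with regular algebraic infinitesimal character transfer to $\GL_{2m+1}$ or $\GL_{2m+2}$ \cite{Art,Tai}. Let $\Pi$ be cuspidal, self-dual and regular algebraic on $\GL_{2m+1}$, with trivial central character. Every member of its global $L$-packet on $\Sp_{2m}$ is cuspidal automorphic. On $\SO_{2m+2}$, the representations with transfer $\Pi\boxplus1$ belong to its $L$-packet and occur with multiplicity one. Tempered packets contain generic members, and the local correspondence respects parabolic induction and cuspidal support \cite{Art,Mou}. The results left unproved in \cite{Art} are supplied by the preprints \cite{AGIKMS,HD}.

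Each such discrete representation has a self-dual Galois representation, with weights given by its infinitesimal character. If the Galois representation is irreducible, the transfer is cuspidal. A cuspidal transfer is tempered and satisfies local-global compatibility at all finite places; see \cite{Car} and the references there.

\section{Symmetric powers and their refinements}

A \emph{refined representation} over $F$ is a $\Pi$ as in \S\ref{input}, unramified outside $\Sigma$, with a labelling $1,\gamma_1^{\pm1},\dots,\gamma_m^{\pm1}$ of its Satake parameters at $p$. We require its Galois representation $V$ to have weights $0,\pm h_1,\dots,\pm h_m$ at each embedding, with $h_1>\dots>h_m>0$, and to satisfy:
\begin{enumerate}
\item[(R1)] $\gamma_1\cdots\gamma_m$ is a simple Frobenius eigenvalue of $\bigwedge^mV$;
\item[(R2)] the submodule $D_1$ of $D=D(V)$ with eigenvalues $\gamma_1,\dots,\gamma_m$ has weights $h_1,\dots,h_m$.
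\end{enumerate}
By (R1), $\gamma_i\neq1$ and $\gamma_i\gamma_j\neq1$ for all $i,j$. So $D_1$ is isotropic, and $D_0=D_1^\perp$ satisfies $D_0/D_1=\mc R$. Put
\[u=q^{h_1+\dots+h_m}\gamma_1\cdots\gamma_m,\qquad \nu=(\ord_pu)/d.\]
We say that $\Pi$ has \emph{small slope} if $h_m>4\nu+2$.

\begin{proposition}\label{sym}
Let $f$ be non-CM and assume \eqref{H}. Then $V=\rho_n|_{G_F}$ comes from a refined representation with
\[h_j=(m+1-j)(k-1),\qquad\gamma_j=(\alpha/\beta)^{d(m+1-j)},\qquad\nu=m(m+1)\ord_p\alpha.\]
It is absolutely irreducible, complex conjugation has trace $-1$, and $H^1_f(F,V)=H^1_f(F,\bigwedge^2V)=0$.
\end{proposition}
\begin{proof}
The Zariski closure of $\rho_f(G_F)$ contains $\mathrm{SL}_2$, which gives irreducibility. Automorphy follows from \cite{NT1} and base change. The first part of \eqref{H} gives (R1). By the second part and weak admissibility, the submodule of $D(\rho_f)$ with eigenvalue $\beta^{-1}$ has weight $k-1$. The symmetric power of this triangulation gives (R2). The trace of complex conjugation follows from oddness of $\rho_f$.

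Both $V$ and $\bigwedge^2V$ are sums of $\rho_{2i}$ with $i$ odd. Over a CM quadratic extension of $F$, a twist of $\Sym^i\rho_f$ is automorphic of unitary type and has enormous image. Its adjoint representation, extended to $G_F$, contains $\rho_{2i}$ because $i$ is odd. The Bloch--Kato Selmer group of this adjoint representation vanishes by the main theorem of \cite{NT2}.
\end{proof}

The next two lemmas produce submodules at classical points and interpolate them.

\begin{lemma}\label{gap}
Let $V'$ be a semistable representation of $G_{F_p}$, and choose $r$ of its Frobenius eigenvalues. Let $\delta$ be the crystalline character whose eigenvalue is their product and whose weight, at each embedding, is the sum of the $r$ largest weights of $V'$. Suppose that at each embedding the gap between the $r$th and $(r+1)$st weights exceeds $2\ord_p\delta(p)$. Then the chosen eigenvalues have strictly smaller valuation than all the others, and they define a submodule of $D(V')$ with determinant $\mc R(\delta)$.
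\end{lemma}
\begin{proof}
Let $v_1\leq v_2\leq\cdots$ be the valuations of all the eigenvalues. Let $s_i\geq0$ be the height of the Newton polygon above the Hodge polygon at $i$, and let $g$ be the sum of the gaps. Then $s_r\leq\ord_p\delta(p)$ and $v_{r+1}-v_r=g+s_{r+1}+s_{r-1}-2s_r\geq g-2s_r>0$. A choice other than the $r$ smallest would give $\ord_p\delta(p)\geq g-s_r$, which is impossible. The chosen generalized eigenspaces are therefore stable under monodromy. By weak admissibility, their total weight falls short of the maximum by at most $s_r$. This is less than each gap, so their weights are maximal.
\end{proof}

For $\Pi$ of small slope, the same polygons show that $\ord_p\gamma_j\leq d(\nu-h_m)<-d$.

\begin{lemma}\label{interp}
Let $\mc D$ be a family of $(\varphi,\Gamma)$-modules over a smooth rigid curve $X$, let $x_0\in X$, and let $\delta:F_p^\times\to\mc O(X)^\times$ be a character. Suppose that $\mc D_x$ has a rank $r$ submodule with determinant $\mc R(\delta_x)$ for $x$ in a set accumulating at $x_0$. Then $\Hom(\mc R(\delta_{x_0}),\bigwedge^r\mc D_{x_0})\neq0$. If this space is a line spanned by a saturated embedding, then near $x_0$ the given submodules are fibres of a submodule of $\mc D$ with determinant $\mc R(\delta)$.
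\end{lemma}
\begin{proof}
Cohomology is computed by a perfect complex compatible with base change \cite{KPX}, so the dimension of this $\Hom$ is upper semicontinuous. Under the second hypothesis, \cite[Theorem 6.3.9]{KPX} interpolates the lines into a direct summand $\mc R(\delta)$ of the underlying module of $\bigwedge^r\mc D$ near $x_0$. (The birational modification there is trivial for a smooth curve.) The Pl\"ucker relations hold on a dense set, hence everywhere.
\end{proof}

Let $V$ be as in Proposition \ref{sym}, and let $w$ be a function on $X$ vanishing at $x_0$. A \emph{parabolic family} over $(X,w)$ is a self-dual family $\mc V$ with $\mc V_{x_0}=V$, together with a submodule $\mc D_1\subset D(\mc V)$ lifting $D_1$, such that $\mc D_1\otimes\langle\chi_p\rangle^{-w}$ is de Rham with weights $h_1,\dots,h_m$ at a dense set of points.

\begin{lemma}\label{rigid}
Two parabolic families over $(X,w)$ are isomorphic over the completed local ring at $x_0$.
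\end{lemma}
\begin{proof}
For fixed weights, being de Rham means that the Sen operator on $D_{\rm dif}^+/t^M$, for $M$ large, is killed by a fixed square-free polynomial (compare \cite{BeCo}). So $\mc D_1\otimes\langle\chi_p\rangle^{-w}$ is de Rham modulo every power of a uniformizer $\varpi$ at $x_0$. Also, a deformation of $D$ contains at most one lift of $D_1$, since $\Hom(D_1,D/D_1)=0$.

Suppose the two orthogonal families agree modulo $\varpi^i$. Glue their reductions modulo $\varpi^{i+1}$ along this isomorphism, and push out to $E[\epsilon]$ by $(a,b)\mapsto a(x_0)+\epsilon(a-b)/\varpi^i$. This map kills $w$. We obtain an orthogonal first-order deformation of $V$ with a de Rham isotropic submodule lifting $D_1$. The submodule and its orthogonal complement give a filtration with de Rham pieces of positive, zero and negative weights. The deformation is therefore de Rham. By purity, $H^1_g=H^1_f$ at every finite place, so its class lies in $H^1_f(F,\bigwedge^2V)=0$. Hence the families agree modulo $\varpi^{i+1}$.
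\end{proof}

\section{The $p$-adic $L$-function}

Let $\Pi$ be refined. Let $\eta$ be trivial or, if $F=\QQ$, the character of our real quadratic field. Call $\xi=\chi\chi_p^a$ \emph{critical} if $\chi$ has finite order, $1\leq a\leq h_m$ and $\xi(-1)=-1$. Let $\omega$ be the Hecke character $(\eta\chi^{-1}\circ\Nm)|\cdot|^a$. Put $\gamma_0=1$, and let $e_j$ be the inverse of Tate's factor $\gamma(0,\omega_p\gamma_j^{\ord_p})$. For example, if $F=\QQ$ and $\eta=1$, then
\[e_j=\frac{1-p^{a-1}\gamma_j^{-1}}{1-p^{-a}\gamma_j}\quad(\chi=1),\qquad e_j=\frac{p^{ra}}{\gamma_j^r\,\mf g(\chi^{-1})}\quad(\chi\text{ of conductor }p^r>1),\]
where $\mf g$ is the Gauss sum. The values to be interpolated are
\[I(\Pi,\eta,\xi)=\Bigl(\frac{\Gamma(a)\prod_j\Gamma(a+h_j)}{(2\pi i)^{(m+1)a}}\Bigr)^d\,e_0e_1\cdots e_m\,L^{\Sigma\cup\{p\}}(a,\Pi\otimes\eta\chi^{-1}).\]
Write $I^+(\Pi)$ for $I(\Pi,1,\chi_p)$ with the vanishing factor $1-q^{a-1}$ omitted. If $\Pi$ is over $\QQ$, $F$ is real quadratic and $\eta\neq1$, inductivity of local factors gives
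\begin{equation}\label{artin}
I(\Pi_F,1,\xi)=I(\Pi,1,\xi)\,I(\Pi,\eta,\xi),\qquad 2I^+(\Pi_F)=I^+(\Pi)\,I(\Pi,\eta,\chi_p).
\end{equation}
Fix $\xi_1=\chi\chi_p$ with $\chi\neq1$ even. By \cite{JS} and (R1), $I(\Pi,\eta,\xi_1)$ and $I^+(\Pi)$ are non-zero.

Let $J$ be the representation of $\operatorname{Res}_{F/\QQ}\GL_m$ of highest weight $(h_j+j)_j$ at each embedding. Fix a tame level supported on $\Sigma$. Let $\mc N(r)$, for $r\geq1$, be the finite-dimensional space of nearly holomorphic forms on $\Sp_{2m}$ of weight $J$ and level $\Gamma_0(p^{2r})$ at $p$, of degree at most the total weight \cite{Sh}. A form has an \emph{expansion} $\sum_Ta(T,R)\qq^T$, polynomial in $R=(4\pi\operatorname{Im}Z)^{-1}$, where $\qq^T=\exp(\pi i\tr TZ)$. We take expansions simultaneously at the finitely many cusps that are tame translates of $\infty$, and omit the cusp from the notation.

The \emph{$\qq$-expansion} is the value at $R=0$. It determines the form, by the transformation law and Zariski density of congruence subgroups. Let $\|\cdot\|$ be its $p$-adic supremum norm. The Hecke operator $U$ of $\operatorname{diag}(p,p^{-1})\in\Sp_{2m}(F_p)$ is normalized to act by $a(T,R)\mapsto a(p^2T,p^2R)$, up to a tame translation. It maps $\mc N(r+1)$ to $\mc N(r)$.

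By \S\ref{input} and strong multiplicity one, forms with the generalized Hecke eigenvalues of $\Pi$ are cuspidal and lie in its packet. The nearly holomorphic ones generate the holomorphic discrete series with lowest type $J$. At $p$ the packet consists of the unramified principal series, on which the non-zero eigenvalues of $U$ are $q^{\sum h_j}\prod\gamma_j^{\pm1}$. So by (R1) the generalized eigenspace $\mc S\subset\mc N(1)$ for $\Pi$ and $U=u$ is an eigenspace of holomorphic cusp forms.

Let $\lambda$ be the projection to $\mc S$ followed by a linear form, and extend it to all $\mc N(r)$ by $\lambda U=u\lambda$. Since $\|UG\|\leq\|G\|$,
\begin{equation}\label{growth}
|\lambda(G)|\ll p^{d\nu r}\|G\|\qquad(G\in\mc N(r)).
\end{equation}
Hence $\lambda$ extends, by $\lambda(G)=\lim\lambda(G_r)$, to the space $\mc N^\natural$ of $\qq$-expansions $G$ for which there are $G_r\in\mc N(r)$ with $\|G-G_r\|=o(p^{-d\nu r})$.

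We now set up the doubling method \cite{PSR}. For $v$ above $\Sigma$, choose a section $\mf s_v$ of the representation of $\Sp_{4m}(F_v)$ induced, without normalization, from $(\omega_v|\cdot|^m)\circ\det$. Its restriction to a maximal compact subgroup is to be a Laurent polynomial in $\xi(\Nm v)$. One choice is the \emph{volume section}, the characteristic function of a small open subgroup in the open doubling orbit. Choose also a totally positive $p$-integral matrix $S$ and a vector $\mf v\in J$. We let $T$ run over the totally positive matrices
\begin{equation}\label{T}
T=\begin{pmatrix}T_1&T_0\\{}^tT_0&S\end{pmatrix},\qquad T_1\equiv0\pmod p,\quad T_0\in\GL_m(O_p).
\end{equation}
Since $m$ is odd, $p$ splits in the CM extension $K_T=F(\sqrt{-\det T})$ of $F$. Let $\theta_T$ be its character.

\begin{proposition}\label{eis}
There are uniformly bounded measures $b_T$ on $\ZZ_p^\times$, independent of $J$, for which
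\begin{equation}\label{E}
\EE(\chi\chi_p^a)=\sum_Tb_T(\xi)\,L^{\{p\}}(1-a,\theta_T\eta\chi)\,\xi(\Nm\det T_0)^{-1}(\Nm\det T_0)^{-m}J(T_0)\mf v\;\qq^{T_1}\qquad(a\geq1)
\end{equation}
defines a bounded measure $\EE$ with the following properties.
\begin{enumerate}
\item[(a)] $\EE(z^a1_{b+p^r\ZZ_p})\in\mc N(r)$ for $1\leq a\leq h_m$.
\item[(b)] $\lambda\EE(\xi)=Z(\xi)I(\Pi,\eta,\xi)$ for critical $\xi$. Here $Z$ is a rational function of the $\xi(\Nm v)$, regular at critical $\xi$. For volume sections $Z$ is constant, and it is non-zero for suitable $\lambda,S,\mf v$.
\item[(c)] Let $d=2$. Define $\EE^+$ by \eqref{E} at $\xi=\chi_p$, with $L(0,\theta_T)$ in place of $L^{\{p\}}(0,\theta_T)$. Then $\EE^+\in\mc N(1)$ and $\lambda\EE^+=Z(\chi_p)I^+(\Pi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We follow \cite{Liu1}; ordinarity enters there only in the projection and in the integral at $p$. Write $\mathsf n(b)$, $\mathsf m(A)$ and $\mathsf w$ for the usual unipotent, Levi and Weyl elements. At infinity take the section of scalar weight $m+a$. At $p$ take the section supported on the big cell with $\mf s_p(\mathsf w\mathsf n(b))=\widehat\Phi(b)$. Here $\Phi(T)=\chi(\Nm(\det T/\det T_0))$ if $T$ is integral and satisfies the two conditions in \eqref{T}, and $\Phi(T)=0$ otherwise. If the conductor of $\chi$ divides $p^r$, then $\widehat\Phi$ is supported on $p^{-r}\Sym(O_p)$ and is $\Sym(O_p)$-periodic. This gives level $\Gamma_0(p^{2r})$ in the first variable.

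The choice at $p$ kills all degenerate Fourier coefficients. Remove the usual normalizing $L$-factors and the archimedean constant. By Shimura's formulas \cite{Sh}, \cite[\S3]{Liu1}, the coefficient at a totally positive $T$ is then
\[\Phi(T)(\Nm\det T)^{a-1/2}L^{\{p\}}(a,\theta_T\eta\chi^{-1})\]
times Laurent polynomials in the $\xi(\Nm v)$, $v\nmid p$, with $p$-adically bounded coefficients. For any other non-degenerate $T$, there is a zero from each real place where $T$ is not positive. It can be cancelled only by a pole of the $L$-function. That requires $\xi=\chi_p$, $\eta=1$ and $\theta_T=1$, in which case there are $d$ such zeroes. So the series is holomorphic in $Z$, except when $d=1$, $\eta=1$ and $\xi=\chi_p$.

Multiply the series by $e_0(\Gamma(a)/(2\pi i)^a)^d$. In the excepted case this makes it zero, and \eqref{E} is zero too. Apply the Maass--Shimura operator with symbol $(\Nm\det T_0)^{-m-a}J(T_0)\mf v$, restrict to $\Sp_{2m}\times\Sp_{2m}$, and take the $S$th coefficient of the $\qq$-expansion in the second variable. The functional equation of $L(s,\theta_T\eta\chi^{-1})$ puts the result in the form \eqref{E}. This is a bounded measure by \cite{DR}, since $\theta_T\eta$ is non-trivial, quadratic and unramified at $p$. It vanishes on even characters. This proves (a). Omitting $1-q^{a-1}$ from $e_0$ gives $\EE^+$.

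For (b) and (c), the doubling identity expresses $\lambda\EE(\xi)$ through local zeta integrals. The unramified ones give the partial $L$-function. Those above $\Sigma$ give $Z$; they converge for $a\geq1$ by temperedness, and for volume sections they are projections to fixed vectors. By the main theorem of \cite{Liu2}, each real place contributes a non-zero constant times $(2\pi i)^{-ma}\prod_j\Gamma(a+h_j)$ in our normalization.

It remains to compute at $p$. Since $\lambda U=u\lambda$, the local component of $\lambda$ extends to an $\mathsf n(\Sym(F_p))$-invariant functional. It factors through the summand $\pi_M\otimes|\det|^{(m+1)/2}$ of the Jacquet module, where $\pi_M$ is unramified with parameters $\gamma_1,\dots,\gamma_m$. In the coordinates $g=\mathsf n(b_2)\mathsf w\mathsf m(X^{-1})\mathsf n(b_1)$ the zeta integral is
\[\int\omega_p(\det X)|\det X|^{-1}\,\widehat\Phi\begin{pmatrix}b_1&-X\\-{}^tX&b_2\end{pmatrix}\,g\lambda\;db_1\,db_2\,d^\times X,\]
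convergent when the exponent of $\omega_p$ is large. The integral over $b_1$ sets $T_1=0$, and the one over $b_2$ averages over $\mathsf n(\Sym(O_p))$. What is left is the Godement--Jacquet integral for $\pi_M\otimes\omega_p$ of the Fourier transform of $\chi(\Nm\det)1_{\GL_m(O_p)}$. By the local functional equation, the result is $e_1\cdots e_m$ times a fixed multiple of the average of $\mathsf w\lambda$. This average is non-zero, because the $\Gamma_0(p)$-fixed vectors surject onto the $\GL_m(O_p)$-fixed vectors of the opposite Jacquet module. The signs $\chi(-1)$ and $(-1)^a$ combine as in \cite{Liu2} if $d=1$, and occur squared if $d=2$.
\end{proof}

If $d\nu<h_m$, Taylor approximation shows that $\EE(\mf f)\in\mc N^\natural$ for every locally analytic $\mf f$. Then $\lambda\EE$ is the unique distribution of order $d\nu$ satisfying (b) and vanishing on even characters. For larger slope the critical values do not determine a distribution, and we use a family to single one out. Fix an integer $e$ divisible by $p-1$, as in the appendix. In a disc $\mf B$ around $w=0$, call the sufficiently large integers divisible by $e$ \emph{large weights}.

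\begin{proposition}\label{family}
Let $\Pi=\Pi_0$ be as in Proposition \ref{sym}. Over some disc $\mf B$ there is a parabolic family whose fibre at each large weight $w$ comes from a refined $\Pi_w$ of small slope, with weights $h_j+w$. There is an $\mc O(\mf B)$-valued distribution $\LL$ of order $d\nu$, vanishing on even characters, such that
\[\LL(w,\xi)=c_wI(\Pi_w,\eta,\xi),\qquad c_w\in\CC_p^\times,\]
for $w=0$ or large and all $\xi$ critical for $\Pi_w$. Near $w=0$ it is unique up to a unit of $\mc O(\mf B)$. If $d=2$, there is also $\LL^+\in\mc O(\mf B)$ with $\LL^+(w)=c_wI^+(\Pi_w)$ for the same $w$.
\end{proposition}
\begin{proof}
\emph{Step 1: the Eisenstein family.} Use volume sections, so that the $b_T$ are defined over $E$. Let $\EE_w$ be the measure for the weight $J\otimes\Nm\det^w$. Write $\mu_T$ for the measure $b_T(\xi)L^{\{p\}}(1-a,\theta_T\eta\chi)$. The usual completion of the Taylor coefficients of a Jacobi form of index $S$ shows that the $T$-term in the full expansion of $\EE_w(\mf f)$ is
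\[\exp(\Delta_R)\Bigl[\int\mf f\Bigl(\frac z{\Nm\det Y}\Bigr)d\mu_T(z)\,(\Nm\det Y)^{w-m}J(Y)\mf v\Bigr]_{Y=T_0}.\]
Here $\Delta_R$ is a $p$-adic unit times $\tr(R\,\partial_YS\,{}^t\partial_Y)$. Fix $a_0>\max(h_m,d\nu)$, and let $\mf f$ be a combination of the $z^a1_{b+p^r\ZZ_p}$ with $1\leq a\leq a_0$. Its $j$th derivative is $O(p^{rj}\|\mf f\|)$, so the terms of degree $j$ in $R$ are $O(p^{2rj}|j!|^{-1}\|\mf f\|)$. As $U^r$ replaces $R$ by $p^{2r}R$, the element $U^r\EE_w(\mf f)$ lies in the space $\mc F$ of the appendix and has norm $O(\|\mf f\|)$ there. Likewise $\EE_w^+\in\mc F$ if $d=2$.

\emph{Step 2: the Hecke algebra.} Proposition \ref{coleman}, for slope $d\nu$, gives a finite module $\mc P$. Let $\mathbf T$ be the $\mc O(\mf B)$-algebra generated by $U$ and the unramified Hecke operators on $\mc P$. Choose $S,\mf v$ and a Fourier coefficient $\lambda$ on $\mc S$ such that $\lambda\EE(\xi_1)\neq0$. Then $(\Pi,u)$ defines a point $x_0$ of $\mathbf T$. Shrinking $\mf B$, we split off the factors $\mathbf T_0$ and $\mc P_0$ at $x_0$. We claim that $\mathbf T_0=\mc O(\mf B)$.

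Let $X$ be the normalization of a component of $\mathbf T_0$. A point above a large weight belongs to a nearly holomorphic eigenform, say of degree $j$. Its top coefficient in $R$ is a holomorphic eigenform, with total weight lowered by $2j$ and $U$-eigenvalue divided by $p^{2j}$. Since $U$ is integral, $2j\leq d\nu$. We may thus pick points accumulating at $x_0$ with the same $j$ and the same weight shift. They carry Galois representations; for non-cuspidal forms, use the Siegel operator. These interpolate to a family $\mc V$ through $V$ \cite[\S7]{Ch}, which is irreducible near $x_0$. So the points are cuspidal, with cuspidal transfer.

At $p$ these representations are constituents of unramified principal series. Lemma \ref{gap} gives rank $m$ submodules, whose determinants come from one analytic character $\delta$ with $\delta(p)=U/p^{2j}$. The character $\delta_{x_0}$ has Frobenius eigenvalue $\gamma_1\cdots\gamma_m$ and total weight $d\sum h_i-2j$. By Lemma \ref{interp} and (R1), $\mc R(\delta_{x_0})$ embeds in $\det D_1$. Its weights are then at least those of $\det D_1$, so $j=0$ by (R2). Lemma \ref{interp} now makes $\mc V$ a parabolic family. By Lemma \ref{rigid}, any two $\mc O(\mf B)$-algebra maps from $\mathbf T_0$ to the functions on a finite cover of $\mf B$ agree. Hence $\mathbf T_0^{\rm red}=\mc O(\mf B)$.

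At a large weight, the $m$ chosen Frobenius eigenvalues have valuation less than $-d$. The local parameter is therefore $\phi\oplus1\oplus\phi^\vee$, where $\phi$ is tempered and has no self-dual summand. The packet at $p$ consists of the representation induced from the representation $\pi_M$ of $\GL_m$ with parameter $\phi$. The corresponding part of its Jacquet module is $\pi_M$, and it has a $\GL_m(O_p)$-fixed vector. So $\phi$ is unramified, and the transfer $\Pi_w$ is refined of small slope. Thus $\mc P_0$ specializes into the eigenspace $\mc S$ of $\Pi_w$ at every large weight. By density $\mathbf T_0$ is reduced, which proves the claim.

\emph{Step 3: interpolation.} Let $U$ act on $\mc P_0$ by $u(w)$, and let $\pr_0$ be the projection to $\mc P_0$. Put
\[\LL(\mf f)=u(w)^{-r}\lambda\bigl(\pr_0U^r\EE_w(\mf f)\bigr),\qquad\LL^+=\lambda(\pr_0\EE^+_w).\]
By Step 1, $\LL$ extends to a distribution of order $d\nu$. Proposition \ref{eis} gives the interpolation formulas for $a\leq a_0$. At a large weight, uniqueness extends them to all critical $a$. Since $\LL(0,\xi_1)\neq0$, we have $c_w\neq0$ after shrinking $\mf B$. A second such distribution $\widetilde\LL$ is proportional to $\LL$ at each large weight, and the ratio is the analytic unit $\widetilde\LL(w,\xi_1)/\LL(w,\xi_1)$.
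\end{proof}

For $F=\QQ$ and $\eta=1$ we define
\begin{equation}\label{Lp}
L_p(s,\rho_n,\alpha)=\LL\bigl(0,\chi_p\langle\chi_p\rangle^{s-1}\bigr),\qquad\frac1\Omega=\frac{c_0\prod_j\Gamma(1+h_j)}{(2\pi i)^{m+1}}.
\end{equation}
The product $\Omega L_p$ depends only on $f,\alpha,n$ and $\Sigma$. When $m(m+1)\ord_p\alpha<k-1$, this is the usual $p$-adic $L$-function, determined by its critical values and its growth. Adding a prime to $\Sigma$ multiplies $\LL$ by an inverse Euler factor of $\mc V$, which is non-zero at $(0,\chi_p)$.

\section{The analytic $L$-invariant}\label{analytic}

In this section $F$ is real quadratic and $\Pi$ is a refined representation over $F$ of small slope. A prime denotes $d/ds$ at $s=1$ along $\chi_p\langle\chi_p\rangle^{s-1}$.

The $p$-units of $K_T$ of relative norm one have rank one. Let $\zeta\in F_p^\times$ be the image of one of infinite order under either embedding, and put $\mc L(K_T)=\log_p(\Nm\zeta)/\ord_p\zeta$. The Gross--Stark formula \cite{DDP,DKV} says that the function interpolating $L^{\{p\}}(1-a,\theta_T\chi)$ vanishes at $\chi_p$ and has derivative $\mc L(K_T)L(0,\theta_T)$. Hence
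\begin{equation}\label{GS}
\EE'\text{ is obtained from }\EE^+\text{ by multiplying the }T\text{-term by }\mc L(K_T).
\end{equation}

Let $W$ be the sum of $(m+1)/2$ copies of the norm form of the quaternion algebra over $F$ ramified exactly at the two real places. It is positive definite of dimension $2m+2$ and split at every finite place. Put $H=\SO(W)$ and $J'=J\otimes\Nm\det^{-m-1}$.

Choose $\pi$ in the packet of $\Pi$, holomorphic at infinity, generic above $\Sigma$ and unramified elsewhere. A generic representation of $\Sp_{2m}(F_v)$ has non-zero theta lift to the split group $\mathrm O_{2m+2}$ \cite{GRS}. Equivalently, its doubling integral at $\xi=\chi_p$ is non-zero on some Siegel--Weil section for $W_v$ \cite[\S11]{GQT}. So we can choose Schwartz functions $\phi_1,\phi_2$ on $W(\mathbf A_f^p)^m$, with algebraic values and standard outside $\Sigma$, and then $\lambda,S,\mf v$, such that $Z(\chi_p)\neq0$ for the sections attached to $\phi_1\otimes\phi_2$. We use these sections for the rest of the section. Let $\mc K\subset H(\mathbf A_f^p)$ be a neat compact open subgroup fixing $\phi_1$ and $\phi_2$, hyperspecial outside $\Sigma$.

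Let $\mc Y$ be the set of $H(F)$-classes of triples $(g,\Lambda,y)$. Here $g\in H(\mathbf A_f^p)/\mc K$, $\Lambda\subset W_p$ is a self-dual lattice, and $y\in\Lambda^m$ spans a direct summand $\langle y\rangle$ of rank $m$. This is a compact $p$-adic manifold. The Gram matrix $(y,y)$ cuts out a submanifold $\mc Y_0$ transversally. Where $(y,y)\equiv0\pmod{p^2}$, define
\[t(g,\Lambda,y)=\bigl(g,\ \langle y/p\rangle+\{l\in\Lambda:(l,y)\equiv0\bmod p\},\ y/p\bigr).\]
Let $\mc U$ be the operator on functions that sums over the fibres of $t$. For a locally $\QQ_p$-analytic $\Psi:\mc Y\to J'$ with $\Psi(yA)=J'({}^tA)\Psi(y)$ for $A\in\GL_m(O_p)$, put
\[\Theta(\Psi)=\sum_{(g,\Lambda,y)\in\mc Y,\ y\in W^m}\phi_1(g^{-1}y)\,\Psi(g,\Lambda,y)\,\qq^{(y,y)}.\]
Comparing coefficients gives $U\Theta=\Theta\mc U$.

\begin{lemma}\label{theta}
We have $\Theta(\Psi)\in\mc N^\natural$. The functional $\mu=\lambda\Theta$ is continuous and depends only on $\Psi|_{\mc Y_0}$.
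\end{lemma}
\begin{proof}
View $\Psi$ as a section of a vector bundle on finitely many Grassmannians. If it is given by an equivariant polynomial on each ball of radius $p^{-r}$, then $\Theta(\Psi)$ is the $\qq$-expansion of a theta series in $\mc N(r)$. The last entry of the highest weight of $J'$ is $h_m-1$. Multiplying by Pl\"ucker coordinates shows that equivariant polynomials realize all jets of order $h_m-1$. A general $\Psi$ is thus approximated to within $O(p^{-rh_m})$, and \eqref{growth} gives the first two assertions.

If $\Psi$ vanishes on $\mc Y_0$, it is a sum, over the two embeddings of $F$, of contractions of $(y,y)$ with equivariant functions $\Psi_1$ valued in $\Hom(\Sym^2,J')$. These are approximated to within $O(p^{-r(h_m-2)})$, and $h_m-2>2\nu$. So we may assume that $\Psi_1$ is locally polynomial. Then $\Theta(\Psi)$ is a sum of Maass--Shimura derivatives of forms of smaller total weight than $J$. Such forms have no component in the packet of $\Pi$, so $\lambda\Theta(\Psi)=0$.
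\end{proof}

Let $\mc T$ be the set of classes of $\tau=(g,\Lambda,y,x)$ with
\[x\in(W\cap\Lambda)^m,\quad(x,x)=S,\quad\phi_2(g^{-1}x)\neq0,\quad(y,y)\equiv0\bmod p,\quad T_0=(y,x)\in\GL_m(O_p).\]
Forgetting $x$ is a local isomorphism $\mc T\to\mc Y$ with finite fibres. Write $\Psi\mapsto\Psi_*$ for summation over these fibres, and put $\mf a(\tau)=\phi_2(g^{-1}x)J'(T_0)\mf v$.

The lattice $\langle x,y\rangle$ is unimodular, and its orthogonal complement in $W_p$ is a hyperbolic plane. Fix one of the two families of maximal isotropic subspaces of $W_p$. It singles out the isotropic line $L$ of this plane for which $\langle y\rangle+(L\cap\Lambda)$ lies in that family modulo $p$. Let $\sigma$ act by $1$ on $\langle x,y\rangle$, by $p^{-1}$ on $L$, and by $p$ on the other isotropic line. Replacing $\Lambda$ by $\sigma\Lambda$ is an automorphism $\sigma$ of $\mc T$.

Choose a generator $l(\tau)$ of $L\cap\Lambda$ that is locally analytic in $\tau$, invariant under $\GL_m(O_p)$ and equivariant under $H(F)$. This is possible because $\mc K$ is neat. Put
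\[C(\tau)=\log_p\Nm\bigl(l(\sigma\tau)/l(\tau)\bigr).\]

\begin{lemma}\label{SW}
There is $c\neq0$ such that $\EE^+=c\,\Theta(\mf a_*)$ and $\EE'=-c\,\Theta((\mf aC)_*)$.
\end{lemma}
\begin{proof}
The local density of a split unimodular matrix of size $2m$ in $\Lambda$ does not depend on the matrix. So at $\xi=\chi_p$, the section $\mf s_p$ is a constant times the Siegel--Weil section of $1_{\Lambda^{2m}}\cdot(\Phi\circ\text{Gram})$. For anisotropic $W$, the Eisenstein series of a Siegel--Weil section is a fixed multiple of the average of the theta series \cite{KR}. Averaging over $\SO(W)$ suffices, since it is transitive on the tuples with a given non-degenerate Gram matrix of size $2m$. This gives the first identity, term by term in $T$.

The $T$-term is a sum over the finitely many $\tau\in\mc T$ with $y$ rational and Gram matrix $T$. The map $\sigma$ permutes them and preserves their contributions. Suppose $\tau$ has period $r$. Then some $\gamma\in H(F)$ fixes $g\mc K$, $x$ and $y$, and carries $\Lambda$ to $\sigma^r\Lambda$. So $\gamma$ is a rotation of the rational plane $\langle x,y\rangle^\perp$, that is, an element of $K_T$ of norm one. It is a unit outside $p$, and it acts on $L$ by some $\zeta$ with $\ord_p\zeta=-r$. Since $l(\sigma^r\tau)=\zeta l(\tau)$,
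\[\frac1r\sum_{i=0}^{r-1}C(\sigma^i\tau)=\frac{\log_p\Nm\zeta}r=-\mc L(K_T).\]
The second identity now follows from \eqref{GS}.
\end{proof}

Next we vary the weight on $H$. Let $\mc X\to\mc Y_0$ parametrize the primitive isotropic vectors $l\in(\Lambda\cap y^\perp)/\langle y\rangle$ for which $\langle y,l\rangle$ lies in the chosen family. The map $t$ lifts to $\mc X$ by keeping $l$, and it commutes with
\[t_+(g,\Lambda,y,l)=\bigl(g,\ \langle y/p,l/p\rangle+p\Lambda,\ y/p,\ l/p\bigr).\]
Let $\mc U_+$ sum over the fibres of $t_+$. For $\kappa$ in a small disc, let $\mc C_\kappa$ be the space of locally analytic $\Psi:\mc X\to J'$ with
\[\Psi(yA,lb)=\langle\Nm\det A\rangle^{2\kappa}\langle\Nm b\rangle^\kappa J'({}^tA)\Psi(y,l)\qquad(A\in\GL_m(O_p),\ b\in O_p^\times).\]
These are the overconvergent forms of \cite{Loe} for the parabolic subgroup of $H$ with Levi $\GL_m\times\GL_1$, and $\mc U$ is the compact Hecke operator of that theory.

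For integers $\kappa\geq0$ divisible by $p-1$, forms of slope less than $h_m+\kappa$ are classical \cite[\S3.9]{Loe}. Their infinitesimal character is $(h_1+2\kappa,\dots,h_m+2\kappa,\kappa)$. A classical eigenform of finite slope lies at $p$ in a constituent of an unramified principal series. Its parameters $\gamma'_1,\dots,\gamma'_{m+1}$ can be labelled so that
\begin{equation}\label{eigen}
\mc U=q^{\sum(h_j+2\kappa)}\gamma_1'\cdots\gamma_m',\qquad\mc U_+/\mc U=q^\kappa\gamma'_{m+1}.
\end{equation}

Let $\mc M$ be the direct factor of the finite slope part of $\mc C_\kappa$ at the point given by $\kappa=0$, $\mc U=u$ and the Hecke eigenvalues of $\Pi\boxplus1$. It is finite and free over a small disc, and $\mc M/\kappa\mc M$ is classical. The local packet of $\Pi\boxplus1$ at $p$ consists of one unramified representation. Since every $\gamma_j$ with $j\geq1$ has negative valuation, $u$ is a simple eigenvalue on it, with $\gamma'_{m+1}=1$. By \S\ref{input}, $\mc M/\kappa\mc M$ is therefore a multiplicity-free semisimple module for the full tame Hecke algebra, and $\mc U_+=\mc U$ on it. We may write
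\[\mc U_+=(1+\kappa B)\,\mc U\quad\text{on }\mc M.\]
The reduction $\overline B$ of $B$ modulo $\kappa$ commutes with the tame Hecke algebra, so it is semisimple.

\begin{proposition}\label{an}
Let $\LL_\Pi$ be the distribution of order $2\nu$, vanishing on even characters, with critical values $I(\Pi,1,\xi)$. Then $\mc M\neq0$, and if $\overline B$ is a scalar, then $\LL_\Pi'=-\overline B\,I^+(\Pi)$.
\end{proposition}
\begin{proof}
On $\mc T\times_{\mc Y}\mc X$ we may regard $l$ as a generator of $L\cap\Lambda$. Extend $\sigma$ by $l\mapsto l/p$, and put
\[\mf a_\kappa(\tau,l)=\mf a(\tau)\langle\Nm\det T_0\rangle^{2\kappa}\langle\Nm(l/l(\tau))\rangle^\kappa.\]
Then $(\mf a_\kappa)_*\in\mc C_\kappa$ and $\mf a_\kappa\circ\sigma=\mf a_\kappa\exp(-\kappa C)$. Write $\Lambda=\langle y,x,l,l'\rangle$, with $l'$ on the other isotropic line. Both $t_+$ and $t\sigma$ send $(\Lambda,y,l)$ to $(\langle y/p,px,l/p,pl'\rangle,y/p,l/p)$. Therefore
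\[\mc U_+\bigl(\mf a_\kappa\exp(-\kappa C)\bigr)_*=\mc U(\mf a_\kappa)_*.\]
Denote projection to $\mc M$ by brackets. Cancelling $\mc U$ and comparing the terms of first order in $\kappa$ gives
\[\overline B\,[\mf a_*]=[(\mf aC)_*]\quad\text{in }\mc M/\kappa\mc M.\]

By Lemma \ref{theta}, $\mu$ is a continuous functional on $\mc C_0$ with $\mu\,\mc U=u\mu$. By the unramified theta correspondence \cite{Ral}, it has the Hecke eigenvalues of $\Pi\boxplus1$. So it factors through $\mc M/\kappa\mc M$. It is non-zero, as $c\mu(\mf a_*)=Z(\chi_p)I^+(\Pi)$. If $\overline B$ is a scalar, Lemma \ref{SW} gives
\[\lambda\EE'=-\overline B\,\lambda\EE^+=-\overline B\,Z(\chi_p)I^+(\Pi).\]
Clearing the denominator of $Z$ and using uniqueness, we find $\lambda\EE=Z\LL_\Pi$ near $\chi_p$. Since $\LL_\Pi(\chi_p)=0$, the left side equals $Z(\chi_p)\LL_\Pi'$. Finally, $Z(\chi_p)\neq0$.
\end{proof}

\section{The arithmetic $L$-invariant}

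For $V$ with its filtration $D_1\subset D_0\subset D$, put
\[\Sel(F,V)=\ker\bigl(H^1(F,V)\to H^1(D/D_0)\bigr).\]
Since $H^0(D/D_0)=0$, a class $b\in\Sel(F,V)$ localizes to a unique class in $H^1(D_0)$. Let $\ell(b)$ be its image in $H^1(D_0/D_1)=\Hom(F_p^\times,E)$. Consider the condition
\begin{equation}\tag{S}\label{S}
b\mapsto\ell(b)|_{O_p^\times}\text{ is injective on }\Sel(F,V).
\end{equation}

\begin{lemma}\label{Linv}
Let $\mc V$ be the family of Proposition \ref{family} over $\QQ$. After shrinking $\mf B$, every $\mc V_w$ satisfies \eqref{S} for both choices of $F$. Moreover, $\ell(\Sel(\QQ,\mc V_w))$ is the line spanned by $\log_p-\mc L(w)\ord_p$ for an analytic function $\mc L(w)$.
\end{lemma}
\begin{proof}
Suppose that $w=0$ and that $\ell(b)$ is unramified. Since $D_1$ has positive weights, $b$ is de Rham at $p$. By purity $b\in H^1_f(F,V)$, which is zero. So \eqref{S} holds at $w=0$.

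The quotient $\mc D_1^\perp/\mc D_1$ is a self-dual deformation of $\mc R$, hence trivial. The groups $\Sel(F,\mc V_w)$, and the kernels in \eqref{S}, are the first cohomology groups of the fibres of perfect complexes over $\mc O(\mf B)$ \cite{KPX}. So \eqref{S} holds near $0$, and $\dim\Sel(\QQ,\mc V_w)\leq1$. On the other hand, the Euler characteristic formulas give $\dim H^1(\QQ,\mc V_w)\geq m+1$ and $\dim H^1(D/D_0)=m$. The Selmer groups over $\QQ$ thus have constant dimension one. They form a line bundle, on which $\ell$ is analytic.
\end{proof}

We put $\mc L(\rho_n,\alpha)=\mc L(0)$. This is the invariant of Greenberg and Benois at $s=1$, with the sign used in \cite{Har}. For the character of an imaginary quadratic field in which $p$ splits, the same recipe gives $\log_p\zeta/\ord_p\zeta$, with $\zeta$ a $p$-unit of norm one.

\begin{proposition}\label{ar}
Let $w$ be a large weight, and apply \S\ref{analytic} to the base change of $\Pi_w$ to the real quadratic field $F$. Then $\overline B=-2\mc L(w)$.
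\end{proposition}
\begin{proof}
Write $V=\mc V_w|_{G_F}$, which is irreducible. As $\overline B$ is semisimple, it suffices to determine its eigenvalues. Each of them is the value $B(x_0)$ at a point above $\kappa=0$ of the algebra generated on $\mc M$ by $B$, $\mc U$ and the unramified Hecke operators. Let $X$ be the normalization of a component through this point, and let $\varpi$ be a uniformizer at $x_0$. We shrink $X$ and pass to finite covers freely. Classical points with large $\kappa$ accumulate at $x_0$. So $X$ carries a self-dual pseudocharacter lifting that of $V\oplus1$.

This pseudocharacter is generically irreducible. Otherwise it would contain a self-dual character lifting $1$, hence the trivial character, whereas $0$ is not a weight when $\kappa>0$. By Ribet's lemma \cite{Rib}, in the form used in \cite{BC}, it is the trace of a family $\mc W$ whose fibre at $x_0$ is a non-split extension
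\[0\to V\to\overline{\mc W}\to E\to0.\]
Let $b\neq0$ be its class. Scale the self-duality $\mc W\to\mc W^\vee$ to be non-zero at $x_0$. Its image there is a quotient of $\overline{\mc W}$ and a subrepresentation of $\overline{\mc W}^\vee$, so it has dimension one. The pairing is therefore not alternating, and $\mc W$ is generically orthogonal.

Define characters $\delta_1$ and $\delta$ of $F_p^\times$ by
\[\delta_1|_{O_p^\times}=\Nm^{\sum h_j}\langle\Nm\rangle^{2m\kappa},\quad\delta_1(p)=\mc U,\qquad\delta|_{O_p^\times}=\langle\Nm\rangle^\kappa,\quad\delta(p)=1+\kappa B.\]
At a classical point $x$ with large $\kappa$, \eqref{eigen} and Lemma \ref{gap} give nested submodules of ranks $m$ and $m+1$, with determinants $\mc R(\delta_{1,x})$ and $\mc R(\delta_{1,x}\delta_x)$. They are isotropic, because their eigenvalues have negative valuation.

At $x_0$, the eigenvalue $\gamma_1\cdots\gamma_m$ is simple on $\bigwedge^m(V\oplus1)$. For both $\mc W$ and $\mc W^\vee$, the $\Hom$ space of Lemma \ref{interp} therefore injects into $\Hom(\det D_1,\bigwedge^mD)$, and it is spanned by a saturated embedding. We obtain a rank $m$ submodule $\mc D'\subset D(\mc W)$ reducing to $D_1$. Taking the annihilator of the submodule for $\mc W^\vee$, we also obtain a rank $m+2$ submodule $\mc D''\supset\mc D'$ whose reduction is an extension of $\mc R$ by $D_0$. Thus $b\in\Sel(F,V)$, and $\mc Q=\mc D''/\mc D'$ reduces to the extension of $\mc R$ by $\mc R$ with class $\ell(b)$. This class is non-zero by \eqref{S}.

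At classical points, $\mc Q_x$ is a quadratic plane, so it is the sum of its isotropic lines $\mc R(\delta_x)$ and $\mc R(\delta_x^{-1})$. As $\mc Q_{x_0}$ is non-split, Lemma \ref{interp} gives two submodules $\mc R(\delta^{\pm1})\subset\mc Q$ with the same reduction. The composite $\mc R(\delta)\to\mc Q/\mc R(\delta^{-1})\cong\mc R(\delta)$ is a unit times $\varpi^i$, for some $i\geq1$. Hence $\delta\equiv\delta^{-1}\pmod{\varpi^i}$, and the two quotient maps identify $\mc Q$ with the fibre product of $\mc R(\delta)$ and $\mc R(\delta^{-1})$ over their common reduction modulo $\varpi^i$. So $\ell(b)$ is proportional to $(\delta-\delta^{-1})/\varpi^i$ modulo $\varpi$. Since $\ell(b)\neq0$ and
\[\delta-\delta^{-1}\equiv2\kappa\,(\log_p\Nm+B(x_0)\ord_p)\pmod{\kappa\varpi},\]
we may scale $b$ so that $\ell(b)=\log_p\Nm+B(x_0)\ord_p$.

The corestriction of $b$ lies in $\Sel(\QQ,\mc V_w)$. Its image under $\ell$ is $\ell(b)|_{\QQ_p^\times}=2\log_p+B(x_0)\ord_p$. Hence $B(x_0)=-2\mc L(w)$.
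\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $f$ be a non-CM newform of weight $k\geq2$, level $N$ and any Nebentypus. Let $p\nmid N$ be odd, and let $\alpha$ be a root of the Hecke polynomial at $p$ satisfying \eqref{H}. Let $n=2m$ with $m$ odd. Then the function \eqref{Lp} vanishes at $s=1$, and
\[L_p'(1,\rho_n,\alpha)=\mc L(\rho_n,\alpha)\prod_{j=1}^m\Bigl(1-\frac{\beta^j}{\alpha^j}\Bigr)\Bigl(1-\frac{\beta^j}{p\,\alpha^j}\Bigr)\cdot\frac{L^\Sigma(1,\rho_n)}\Omega.\]
In particular, the zero is simple if and only if $\mc L(\rho_n,\alpha)\neq0$.
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] The Euler factors at $\Sigma$ are finite and non-zero at $s=1$. Restoring them on both sides gives Conjecture \ref{conj}(ii) for the primitive $L$-function.
\item[(ii)] Under \eqref{H}, the other symmetric powers have no trivial zero. For odd $n$, no Frobenius eigenvalue is a power of $p$. For even $m$, the points $s=0,1$ are not critical.
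\item[(iii)] The proof uses $f$ only through Proposition \ref{sym}. It applies to any refined representation over $\QQ$ that has the properties listed there over both choices of $F$.
\end{enumerate}
\end{remark}

\begin{proof}
By the remark after \eqref{Lp}, we may enlarge $\Sigma$ to contain the primes ramified in the real quadratic field $F$. Let $\eta$ be the character of $F$. Let $\LL$, $\LL_\eta$ and $\LL_F$ be the distributions of Proposition \ref{family} for $(\QQ,1)$, $(\QQ,\eta)$ and $(F,1)$. By Lemma \ref{rigid}, they belong to one family $\mc V$ and to its restriction to $G_F$.

Rescale $\LL_F$ and $\LL_F^+$ by a unit so that $\LL_F(w,\xi_1)=\LL(w,\xi_1)\LL_\eta(w,\xi_1)$. At a large weight, $\LL_F$ and $\LL\LL_\eta$ have order $2\nu$, and by \eqref{artin} they have the same critical values. So they agree at all large weights, and hence $\LL_F=\LL\LL_\eta$ on $\mf B$.

Propositions \ref{an} and \ref{ar} give
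\[\LL_F'(w)=2\mc L(w)\,\LL_F^+(w)\]
at every large weight. Both sides are analytic, by Proposition \ref{family} and Lemma \ref{Linv}, so the identity holds at $w=0$. There $\LL(0,\chi_p)=0$, and \eqref{artin} turns the identity into
\[L_p'(1,\rho_n,\alpha)\,\LL_\eta(0,\chi_p)=\mc L(\rho_n,\alpha)\,c_0I^+(\Pi)\,\LL_\eta(0,\chi_p).\]
By \eqref{artin} and $I^+(\Pi_F)\neq0$, the factor $\LL_\eta(0,\chi_p)$ is non-zero. Cancelling it and writing out the non-zero number $c_0I^+(\Pi)$ gives the theorem.
\end{proof}

\appendix
\section{Slope decompositions in parallel weight}

The families in Proposition \ref{family} have unbounded degree of near holomorphy. We decompose them using Dwork's theory \cite{Mon} and Coleman's device \cite{Col} of dividing by a lift of the Hasse invariant.

Fix a holomorphic form $A$ of level prime to $p$ and parallel scalar weight $e$, divisible by $p-1$, whose expansions are $1$ modulo $p$. A high power of the Hasse invariant has such a lift, by ampleness. Write $w=ei$ and fix an integer $i_0\geq0$. Let $\mc F$ be the space of expansions $G$, with bounded coefficients in $J\otimes E\langle i,R/p\rangle$, such that $G(i)$ lies in the space $\mc N(1)$ of weight $J\otimes\Nm\det^{ei}$ for every integer $i\geq i_0$. Give it the supremum of the Gauss norms. The operator $U$ and the unramified Hecke operators act on $\mc F$, with norm at most one, by their formulas on expansions.

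\begin{proposition}\label{coleman}
For every $h\geq0$ there are a disc $\mf B$ around $0$, a finite Hecke-stable $\mc O(\mf B)$-module $\mc P$ of expansions, and a bounded map $\pr:\mc F\to\mc P$ with the following properties. Its image generates $\mc P$, and it commutes with $U$ and the Hecke operators. Whenever $G(i)$ is a classical form, for an integer $i$ in the disc, $(\pr G)(i)$ is its component of slope at most $h$.
\end{proposition}
\begin{proof}
Choose an affine open $Y$ of the integral Hilbert--Siegel moduli scheme \cite{Lan}, dense in the special fibre, on which $A$ is invertible and the Hodge bundle is free. Choose a splitting of the Hodge filtration on $Y$ congruent modulo $p^2$ to the unit root splitting. A nearly holomorphic form is a polynomial function of splittings \cite[\S2]{Liu1}, and we measure these by a coordinate $R$ from the chosen one. The disc $|R|\leq p^{-1}$ is the same as the one centred at the unit root splitting.

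Choose functions $X_1,\dots,X_D$ on $Y$ lifting a Noether normalization of the special fibre. For $r\geq1$ close to $1$, let $Y_r$ be the corresponding neighbourhood of the tube $Y_1$ of the special fibre; it is finite over the polydisc of radius $r$. Canonical subgroups overconverge, so forms of level $\Gamma_0(p^2)$ give functions on $\mc Z_r=Y_r\times\{|R|\leq p^{-1}\}$. By the $\qq$-expansion principle, their norm on $\mc Z_1$ is the norm of their expansion.

\emph{Compactness.} A power $U^c$ that acts trivially on the tame level structure is defined by a lift $\varphi$ of a power of Frobenius. After dividing forms by $A^i$, it has the shape
\[G\longmapsto\psi\bigl(\mathsf a^i\,\mathsf J\,G(\mathsf b+p^2\mathsf L R)\bigr).\]
Here $\psi$ is the normalized trace of $\varphi$, and $\mathsf a,\mathsf b,\mathsf J,\mathsf L$ are overconvergent. On $Y_1$ we have $\mathsf a\equiv1\bmod p$, $\mathsf b\equiv0\bmod p^2$, and $\mathsf L$ is integral, because Frobenius contracts splittings towards the unit root one. For $r>1$ close to $1$, the trace $\psi$ enlarges the radius $r$ \cite{Mon}, and the substitution enlarges the radius in $R$. So $U^c$ is a compact operator on $J\otimes\mc O(\mc Z_r)\widehat\otimes E\langle i\rangle$.

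\emph{A growth estimate.} Let $g$ be a regular function on the $\Gamma_0(p^2)$-cover of $Y_E$, with poles of order $O(j)$ at infinity. We claim that
\[|g|_{Y_r}\leq r^{O(j)}|g|_{Y_1}.\]
We have $|g|_{Y_r}=\max_l|g_l|_r^{1/l}$, where the $g_l$ are the coefficients of the characteristic polynomial of $g$ over the polydisc and $|\cdot|_r$ is the Gauss norm. The $g_l$ lie in a fixed finite extension of $E(X_1,\dots,X_D)$ and have poles of order $O(j)$. So a non-zero $g_l$ divides a non-zero polynomial of degree $O(j)$, namely the constant term of its minimal equation with denominators cleared. Gauss norms are multiplicative and non-decreasing in $r$. Hence $|g_l|_r\leq r^{O(j)}|g_l|_1$, which proves the claim.

\emph{Overconvergence of families.} Let $G\in\mc F$ have norm one, and let $G_j$ be the $j$th finite difference of $G(i)/A^i$ at $i_0$. As a function of $i$, this quotient is analytic and bounded by one on the unit disc. So $G_j$ has norm at most $|j!|$ on $\mc Z_1$. It is a combination of the forms $G(i)/A^i$ with $i_0\leq i\leq i_0+j$, so its coefficients in $R$ have poles of order $O(j+1)$. Its norm on $\mc Z_r$ is thus at most $r^{O(j+1)}|j!|$. On $|i|\leq p^{-1}$, the polynomial $j!\binom{i-i_0}j$ has norm at most $p^{-\lfloor j/p\rfloor}$. For $r$ close to $1$, the Newton series $\sum_jG_j\binom{i-i_0}j$ therefore converges on $\mc Z_r\times\{|i|\leq p^{-1}\}$, with a bound independent of $G$.

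This embeds $\mc F$ continuously in a Banach module on which $U^c$ is compact. Over a smaller disc, the part of slope at most $ch$ for $U^c$ is a finite direct summand, and its projector $\pr$ is a limit of polynomials in $U^c$ \cite{Col}. Let $\mc P$ be the span of $\pr\mc F$. Its elements are limits of $\mc O(\mf B)$-combinations of elements of $\mc F$, so they have expansions and are determined by them. Equivariance and compatibility with specialization hold for polynomials in $U^c$, and hence for $\pr$.
\end{proof}

\end{document}
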